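\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}

\title{All-Pairs Min Cut Values with Pure Differential Privacy\\ and Polylogarithmic Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the private release of all pairwise min cut values of an $n$-vertex graph with non-negative edge weights. The best known additive error was $\tilde O(\sqrt n)$, under approximate differential privacy, against a polylogarithmic lower bound [Aamand et al., 2026].

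We close this exponential gap by giving a pure $\eps$-DP algorithm with error $O(\log^9 n/\eps)$, for arbitrary weights. The algorithm does not run in polynomial time. It follows from two results. First, for any family of Lipschitz queries, linear or not, packing is the only obstacle to pure privacy up to polylogarithmic factors. Second, after weight changes of total size $m$, the min cut values of a graph can be described to precision $\alpha$ with $O((m/\alpha)\log^3 n)$ bits, given the original graph.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be a graph with $n$ vertices and non-negative weights. The \emph{min cut value} $\lambda_G(s,t)$ is the least total weight of the edges leaving a vertex set that contains $s$ but not $t$. Cuts have been studied under differential privacy (DP) in several forms, among them global min cut~\cite{GLMRT10}, min $s$-$t$ cut~\cite{DMN23}, Gomory--Hu trees~\cite{GHprivate}, and the release of all cut values~\cite{EKK26,LM26}. The usual model is edge-neighboring, in which the algorithm must hide a change of at most one in the weight of a single edge.

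The error needed for min $s$-$t$ cuts depends on whether the cuts themselves must be exhibited. If they must, the optimal error is $\tilde\Theta(n)$, for one pair~\cite{DMN23} as well as for all pairs~\cite{GHprivate}. If values suffice, one pair costs only $O(1/\eps)$. For all pairs, Aamand, Chen, Dalirrooyfard, Mitrovi\'c, Silwal and Xu~\cite{APMC} recently used the sparse vector technique to obtain an $(\eps,\delta)$-DP algorithm with error
\[
O\!\left(\frac{\sqrt{n\log(1/\delta)}}{\eps}\,\log\frac n\beta\right)
\]
and failure probability $\beta$. To our knowledge this is the best previous bound. They also proved an $\Omega(\log^{3/2}n)$ lower bound. They asked where the truth lies in this exponential gap, and whether $\tilde O(\sqrt n)$ can be beaten even when one endpoint is fixed.

We show that the optimal error is polylogarithmic, for both versions of the problem and already under pure privacy.

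\begin{theorem}\label{thm:main}
Let $\eps>0$, $\beta\in(0,1/2)$ and $n\ge3$. There is an $\eps$-DP algorithm that, given any $n$-vertex graph $G$ with non-negative weights, outputs numbers $\tilde\lambda(s,t)$ such that, with probability at least $1-\beta$,
\[
\max_{s\ne t}|\tilde\lambda(s,t)-\lambda_G(s,t)|=O\!\left(\frac{\log^9n+\log^6n\,\log(1/\beta)}{\eps}\right).
\]
\end{theorem}

The privacy guarantee covers any change of $\ell_1$ norm at most one in the weights, which is stronger than edge-neighboring privacy. In the other direction, the reduction of~\cite{APMC} and recent lower bounds for prefix sums~\cite{BDL26,HL26} show that error $\Omega(\log^2(n\eps)/\eps)$ is necessary (Corollary~\ref{cor:lower}). Theorem~\ref{thm:main} concerns error only: unlike the algorithm of~\cite{APMC}, ours does not run in polynomial time.

\paragraph{Techniques.}
Along a fixed Gomory--Hu tree, min cut values respond to a weight change much as prefix sums do. The tree, however, depends on the private weights and cannot be released with small error. Our algorithm never tries to learn it. Instead we prove a general result (Theorem~\ref{thm:generic}): a vector of Lipschitz queries can be released privately whenever its values on every ball of inputs have a small cover. The packing argument of Hardt and Talwar~\cite{HT10} shows that this condition is also necessary, up to polylogarithmic factors. For linear queries, mechanisms that nearly match geometric lower bounds were known~\cite{HT10,NTZ13}.

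The algorithm answers random samples of the queries, of doubling size. Each answer must be exactly consistent with the earlier ones, and is chosen by the inverse sensitivity mechanism~\cite{MT07,AD20}. Maintaining the set of consistent inputs is an idea from the median mechanism~\cite{RR10}. An Occam's razor argument~\cite{BEHW87} shows that most answers are accurate, and we then repeat on the truncated residual, which is sparse. Truncated residuals also appear in the recent work of Fan, Liu and Zou on private distances~\cite{FLZ26}.

It remains to bound the covering numbers of min cut values (Theorem~\ref{thm:cover}). This is a purely combinatorial statement, so its proof may use the Gomory--Hu tree freely. We show that a small random part of the tree of a perturbed graph, together with the unperturbed graph, predicts most min cut values. The main tool is the monogamy inequality for cuts~\cite{HHM13,BNOSSW15}.

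\paragraph{Open Problems.}
Two questions remain. The first is whether polylogarithmic error, or indeed any error polynomially below $\sqrt n$, can be achieved in polynomial time. The second is the exact power of $\log n$, which for pure DP lies between $2$ and $9$.

\section{Preliminaries}

We identify a graph on $V$ with its weight vector in $\R_{\ge0}^{\binom V2}$ and measure the distance between graphs by $\|G-H\|_1$. For $S\subseteq V$, let $d_G(S)$ be the weight of the edges leaving $S$. A set \emph{separates} two vertices if it contains exactly one of them. We write $\lambda_G$ for the vector of all $\binom n2$ min cut values. Clearly $\|\lambda_G-\lambda_H\|_\infty\le\|G-H\|_1$.

\begin{definition}[Differential Privacy]\label{def:dp}
An algorithm $\mathcal A$ with inputs in a metric space $(\cX,\dist)$ is \emph{$\eps$-DP} if $\Pr[\mathcal A(x)\in O]\le e^{\eps\dist(x,x')}\Pr[\mathcal A(x')\in O]$ for all $x,x'\in\cX$ and all events $O$.
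\end{definition}

For graphs this implies $\eps$-DP in the edge-neighboring model. Privacy parameters add under adaptive composition~\cite{DR14}. We use the exponential mechanism in the following form.

\begin{lemma}[\cite{MT07,DR14}]\label{lem:em}
Let $\mathcal Z$ be a finite set, and let $s_z\colon\cX\to\R$ be $1$-Lipschitz for each $z\in\mathcal Z$. Choosing $z$ with probability proportional to $\exp(-\eps_0s_z(x)/2)$ is $\eps_0$-DP. For every $k>0$, with probability at least $1-e^{-k}$ the chosen $z$ satisfies
\[
s_z(x)<\min_{z'}s_{z'}(x)+2(\ln|\mathcal Z|+k)/\eps_0 .
\]
\end{lemma}

\begin{definition}[Local Covers]
A map $F\colon\cX\to\R^N$ is \emph{$(\alpha,\gamma)$-coverable} if, for all $x\in\cX$ and $m>0$, the set $\{F(x'):\dist(x,x')\le m\}$ can be covered by at most $e^{\gamma m}$ balls of radius $\alpha$ in the $\ell_\infty$ norm.
\end{definition}

\paragraph{Gomory--Hu trees.}
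Every graph $H$ has a \emph{Gomory--Hu tree}~\cite{GH61}. This is a tree on $V$ in which the two sides of each tree edge $uv$ form a min $u$-$v$ cut of $H$. If each tree edge is weighted by the value of its cut, then $\lambda_H(a,b)$ is the weight of the lightest edge on the tree path from $a$ to $b$. We also use the standard inequality $\lambda_H(a,c)\ge\min\{\lambda_H(a,b),\lambda_H(b,c)\}$.

\paragraph{Terminal cut functions.}
Fix a non-empty set $Q\subseteq V$ of terminals. The \emph{trace} of $S\subseteq V$ is $S\cap Q$. For $A\subseteq Q$, put
\[
h^Q_G(A)=\min\{d_G(S):S\cap Q=A\}.
\]
The function $h=h^Q_G$ is submodular, with $h(\emptyset)=0$ and $h(A)=h(Q\setminus A)$. For pairwise disjoint $X,Y,C\subseteq Q$, define
\begin{align*}
\partial h(X,Y)&=h(X\cup Y)-h(X),\\
I_h(X;Y)&=h(Y)-\partial h(X,Y),\\
I_h(X;Y\mid C)&=I_h(X;Y\cup C)-I_h(X;C)=\partial h(C,Y)-\partial h(X\cup C,Y).
\end{align*}
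By submodularity, $\partial h(X,Y)$ is non-increasing in $X$, and $I_h(X;Y)$ is symmetric, non-negative and non-decreasing in both arguments. Cut functions of graphs satisfy one further inequality. Its short proof is recalled in Appendix~\ref{app:mono}.

\begin{lemma}[Monogamy \cite{HHM13,BNOSSW15}]\label{lem:mono}
For pairwise disjoint $X,Y,C\subseteq Q$, we have $I_h(X;Y\mid C)\ge I_h(X;Y)$.
\end{lemma}

\section{Algorithm for Pure DP All-Pairs Min-Cut Values}

Theorem~\ref{thm:main} follows from the two theorems below. We prove the first in this section and the second in Section~\ref{sec:cover}.

\begin{theorem}\label{thm:generic}
Let $N\ge2$, $L=\lceil\log_2N\rceil+1$, $\eps,\alpha>0$ and $\beta\in(0,1/2)$. Suppose that $F\colon\cX\to\R^N$ satisfies $\|F(x)-F(x')\|_\infty\le\dist(x,x')$ for all $x,x'$, and is $(\alpha,\gamma)$-coverable with $\gamma=\eps/(640L^4)$. Then there is an $\eps$-DP algorithm that, on every input $x$, outputs with probability at least $1-\beta$ a vector $y$ with
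\[
\|y-F(x)\|_\infty=O\!\left(L^2\alpha+L^6\log(L/\beta)/\eps\right).
\]
\end{theorem}

\begin{theorem}\label{thm:cover}
There is an absolute constant $C_0$ such that, for all $n\ge3$ and $\alpha>0$, the map $G\mapsto\lambda_G$ is $(\alpha,\,C_0\alpha^{-1}\log^3n)$-coverable.
\end{theorem}

We now describe the algorithm for Theorem~\ref{thm:generic}. For $\ell\ge1$, set
\[
\eps_0=\frac{\eps}{2L^2},\qquad k_\ell=2^{\ell-1}\left\lceil4L\ln\frac{6L^2}{\beta}\right\rceil,\qquad m_\ell=\frac{20Lk_\ell}{\eps_0},
\]
and let $m_0=0$. Increasing $\alpha$ preserves coverability and $m_1=O(L^4\log(L/\beta)/\eps)$. We may therefore assume $\alpha\ge m_1$ and aim for error $9L^2\alpha$.

The algorithm first releases $F(x)$ with independent Laplace noise of scale $2N/\eps$ in each coordinate. This is $(\eps/2)$-DP. Since $\alpha\ge(2/\eps)\ln(2N/\beta)$, the error is at most $N\alpha$ with probability at least $1-\beta/2$. We subtract the released vector from $F$, and add it back at the end. From now on we may thus expect $\|F(x)\|_\infty\le N\alpha$. Let $\Gamma$ be the set of multiples of $\alpha$ in $[-N\alpha,N\alpha]$.

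The rest of the algorithm consists of $L$ rounds. A round starts from a public estimate $y\in\Gamma^N$, a tolerance $\tau\ge\alpha$ and a number $M\le N$. The intended invariant is that $|y_i-F_i(x)|\le\tau$ for all but at most $M$ coordinates. Initially $(y,\tau,M)=(0,\alpha,N)$. Each round computes a new $y$, after which we replace $\tau$ by $\tau+8L\alpha$ and $M$ by $M/2$. The final $y$ is the output.

\paragraph{One round.}
For $x'\in\cX$, let $g_i(x')$ be the multiple of $\alpha$ in $[F_i(x')-\tau,\,F_i(x')+\tau]$ that is closest to $y_i$. Then $g_i(x')$ lies between $y_i$ and $F_i(x')$, and it equals $y_i$ exactly when $|F_i(x')-y_i|\le\tau$. It is the median of $y_i$ and the smallest and largest multiples of $\alpha$ in the interval, so
\begin{equation}\label{eq:g}
|F_i(x')-F_i(x'')|\le2\alpha\quad\Longrightarrow\quad|g_i(x')-g_i(x'')|\le2\alpha .
\end{equation}
Let $\cX_0$ be the set of inputs $x'$ such that $\|F(x')\|_\infty\le N\alpha$ and $g(x')$ differs from $y$ in at most $M$ coordinates. Note that $g(x')\in\Gamma^N$ for $x'\in\cX_0$. Let $J$ be the first index with $k_J\ge M$, so that $J\le L$. For $\ell=1,\dots,J$, do the following.
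\begin{enumerate}
\item Form $P_\ell\subseteq[N]$ by including each coordinate independently with probability $\min\{1,k_\ell/M\}$.
\item Call $z\in\Gamma^{P_\ell}$ a \emph{candidate} if it differs from $y|_{P_\ell}$ in at most $2k_\ell$ coordinates and the set
\[
\cX(z)=\{x'\in\cX_{\ell-1}:g(x')|_{P_\ell}=z\}
\]
is non-empty. If there is no candidate, end the round and keep $y$.
\item Choose a candidate $z_\ell$ by the exponential mechanism with parameter $\eps_0$ and scores $\dist(x,\cX(z))$. Put $\cX_\ell=\cX(z_\ell)$.
\end{enumerate}
Since $P_J=[N]$, the vector $z_J$ lies in $\Gamma^N$. It is the new estimate.

The true input need not belong to $\cX_\ell$, and its distance from $\cX_\ell$ may far exceed the error we aim for. What matters is that the later answers agree \emph{exactly} with the earlier ones. Because of this, the errors of successive steps add up, instead of doubling.

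\begin{lemma}\label{lem:occam}
Let $\ell<J$. With probability at least $1-e^{-k_\ell/(4L)}$ over $P_\ell$, the following holds. If $x',x''$ are within distance $m_{\ell+1}$ of $x$ and $g(x')|_{P_\ell}=g(x'')|_{P_\ell}$, then $|g_i(x')-g_i(x'')|\le8\alpha$ for all but at most $M/(2L)$ coordinates $i$.
\end{lemma}

\begin{proof}
Before drawing $P_\ell$, partition the ball of radius $m_{\ell+1}$ around $x$ into at most $e^{\gamma m_{\ell+1}}$ classes, on each of which $F$ has diameter at most $2\alpha$. Pick a representative of each class. Call a coordinate \emph{far} for two representatives if their values of $g$ differ there by more than $4\alpha$. If two representatives have more than $M/(2L)$ far coordinates, then $P_\ell$ misses all of these with probability at most $e^{-k_\ell/(2L)}$. There are at most $e^{2\gamma m_{\ell+1}}=e^{k_\ell/(4L)}$ pairs of representatives. So, with the stated probability, $P_\ell$ contains a far coordinate of every such pair.

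Now take $x',x''$ as in the statement. By \eqref{eq:g}, their representatives have no far coordinate in $P_\ell$, and hence have at most $M/(2L)$ far coordinates in all. In every other coordinate, \eqref{eq:g} gives $|g_i(x')-g_i(x'')|\le2\alpha+4\alpha+2\alpha$.
\end{proof}

\begin{lemma}\label{lem:round}
Suppose that $x\in\cX_0$ at the start of a round. With probability at least $1-\beta/(2L)$, the new estimate is within $\tau+8L\alpha$ of $F(x)$ in all but at most $M/2$ coordinates.
\end{lemma}

\begin{proof}
For the analysis, we construct inputs $x_\ell\in\cX_\ell$ with $\dist(x,x_\ell)\le m_\ell$, starting from $x_0=x$. Suppose that $x_{\ell-1}$ has been chosen, before $P_\ell$ is drawn. The vector $g(x_{\ell-1})$ differs from $y$ in at most $M$ coordinates. By the Chernoff bound, $P_\ell$ contains at most $2k_\ell$ of them, except with probability $e^{-k_\ell/3}$. In that case $g(x_{\ell-1})|_{P_\ell}$ is a candidate with score at most $m_{\ell-1}$.

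The number of candidates is at most $(1+2N^2)^{2k_\ell}\le e^{4Lk_\ell}$. By Lemma~\ref{lem:em}, except with probability $e^{-k_\ell}$, the chosen candidate has score less than
\[
m_{\ell-1}+10Lk_\ell/\eps_0\le m_\ell .
\]
We can then choose $x_\ell$.

Each step has three failure events: the two above and that of Lemma~\ref{lem:occam}. Each has probability at most $e^{-k_1/(4L)}\le\beta/(6L^2)$, so with probability at least $1-\beta/(2L)$ none occurs in the round. Assume this.

Since $\dist(x,x_1)\le m_1\le\alpha$, we have $\|g(x)-g(x_1)\|_\infty\le2\alpha$ by \eqref{eq:g}. For $1\le\ell<J$, both $x_\ell$ and $x_{\ell+1}$ belong to $\cX_\ell$, so Lemma~\ref{lem:occam} applies to them. Summing over $\ell$, the vector $z_J=g(x_J)$ is within $8L\alpha$ of $g(x)$ in all but at most $M/2$ coordinates. Finally, $\|g(x)-F(x)\|_\infty\le\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
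The sets $\cX_\ell$ and the candidates depend only on earlier outputs and on the samples $P_\ell$, which we may treat as public. The distance to a fixed non-empty set is $1$-Lipschitz. The algorithm therefore composes one $(\eps/2)$-DP step with at most $L^2$ steps that are $\eps_0$-DP, and is $\eps$-DP.

If the Laplace step succeeds, then $x\in\cX_0$ in the first round. The conclusion of Lemma~\ref{lem:round} says that $x\in\cX_0$ again in the next round. Hence, with probability at least $1-\beta$, after $L$ rounds the error exceeds $\alpha+8L^2\alpha\le9L^2\alpha$ in at most $N/2^L<1$ coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:generic} to $F(G)=\lambda_G$, with $N=\binom n2$ and $L=O(\log n)$. By Theorem~\ref{thm:cover}, its hypothesis holds for $\alpha=640C_0L^4\log^3n/\eps=O(\log^7n/\eps)$.
\end{proof}

The output is always within $N\alpha$ of the initial Laplace estimate. Taking $\beta=N^{-2}$ therefore also gives expected maximum error $O(\log^9n/\eps)$.

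\paragraph{Running Time.}
Fix a min cut for every pair and the value of $g$. This splits each set $\cX(z)$ into finitely many sets described by linear inequalities in the weights. The scores can thus be computed by linear programming, but there are exponentially many programs and candidates.

\section{Covering the Min-Cut Values of Nearby Graphs}\label{sec:cover}

In this section we prove Theorem~\ref{thm:cover}. Fix graphs $G$ and $H$ with $\|G-H\|_1\le m$, and put $\kappa=m/\alpha$. Our goal is a short description from which someone who knows $G$ can recover $\lambda_H$ up to error $O(\alpha)$.

We begin with a way to compare the two graphs. Fix a terminal set $Q$, and write $h=h^Q_G$ and $h'=h^Q_H$. A \emph{move} is a pair $(A,Y)$ of disjoint subsets of $Q$ with $Y\ne\emptyset$. Its two \emph{sides} are $A$ and $Q\setminus(A\cup Y)$. Two moves are \emph{compatible} if some side of one and some side of the other together cover $Q$. In particular, $(A,Y)$ and $(A',Y')$ are compatible if they are \emph{nested}, meaning $A\cup Y\subseteq A'$, or \emph{disjoint}, meaning $(A\cup Y)\cap(A'\cup Y')=\emptyset$. The next lemma extends the disjointness of isolating cuts~\cite{LP20}.

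\begin{lemma}\label{lem:bv}
If the moves $(A_i,Y_i)$ are pairwise compatible, then
\[
\sum_i|\partial h(A_i,Y_i)-\partial h'(A_i,Y_i)|\le2\|G-H\|_1 .
\]
\end{lemma}

\begin{proof}
By continuity, we may assume that distinct cuts $\{S,V\setminus S\}$ have distinct values in $G$. The same then holds in $G_\theta=(1-\theta)G+\theta H$ for all but finitely many $\theta\in[0,1]$. Fix such a $\theta$, and let $S(A)$ be the unique set attaining $h^Q_{G_\theta}(A)$. Then $S(Q\setminus A)=V\setminus S(A)$. If $A\subseteq A'$, submodularity shows that $S(A)\cap S(A')$ also attains $h^Q_{G_\theta}(A)$, so $S(A)\subseteq S(A')$. Consequently, $A\cup A'=Q$ implies $S(A)\cup S(A')=V$.

Let $W_i=S(A_i\cup Y_i)\setminus S(A_i)$. This set avoids $S(A)$ for both sides $A$ of the $i$th move. Compatibility therefore makes the sets $W_i$ pairwise disjoint. An edge that crosses exactly one of $S(A_i)$ and $S(A_i\cup Y_i)$ has an endpoint in $W_i$. So the derivative of $\partial h^Q_{G_\theta}(A_i,Y_i)$ in $\theta$ is at most, in absolute value, the sum of $|G_e-H_e|$ over the edges $e$ that meet $W_i$. Each edge meets at most two of the sets $W_i$. Summing over $i$ and integrating over $\theta$ proves the lemma.
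\end{proof}

\paragraph{Closed terminal sets.}
Fix a Gomory--Hu tree $\cT$ of $H$. The \emph{hull} of a set $U$ in a tree is the smallest subtree containing it. The \emph{closure} $\overline U$ consists of $U$ and the vertices of degree at least three in its hull in $\cT$. Equivalently, $\overline U$ is the set of medians in $\cT$ of triples of vertices of $U$, with repetitions allowed. We have $|\overline U|\le2|U|$. A set is \emph{closed} if it equals its closure.

For a closed set $Q$, suppressing the vertices outside $Q$ in its hull gives a tree $\cT_Q$ on $Q$. A \emph{tree set} of $Q$ is one side $X$ of an edge $uv$ of $\cT_Q$. We call the endpoint $u\in X$ its \emph{inner end} and $v$ its \emph{outer end}. Every edge of $\cT$ on the path from $u$ to $v$ defines a cut with trace $X$. Taking the lightest one gives
\begin{equation}\label{eq:tree}
h'(X)=\lambda_H(u,v),\qquad\text{so}\qquad h'(A)\ge h'(X)\ \text{ for every }A\subseteq Q\text{ separating }u,v .
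\end{equation}

\begin{definition}\label{def:bad}
Let $Q$ be closed. A move $(X,Y)$ is \emph{bad} if $X=\emptyset$ and $|h(Y)-h'(Y)|>\alpha$, or if $X$ is a tree set and
\[
\partial h(X,Y)<\min\bigl\{\partial h'(X,Y),\ \max\{0,\,h'(Y)-h'(X)\}\bigr\}-\alpha .
\]
\end{definition}

The second condition says that adding $Y$ to $X$ is cheaper in $G$ than in $H$, and cheap enough to suggest a cut that $H$ does not have. The following lemma is the core of the proof. Note that its moves need not be compatible.

\begin{lemma}\label{lem:bad}
Let $Q$ be closed, and let $(X_i,Y_i)$ be a family of bad moves such that the hulls of the sets $Y_i$ in $\cT_Q$ are pairwise disjoint. Then the family has at most $44\kappa(1+\log_2n)$ members.
\end{lemma}

\begin{proof}
A bad move has $|\partial h-\partial h'|>\alpha$. By Lemma~\ref{lem:bv},
\begin{equation}\label{eq:compat}
\text{a pairwise compatible family of bad moves has at most $2\kappa$ members.}
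\end{equation}
The moves with $X_i=\emptyset$ are pairwise disjoint, so there are at most $2\kappa$ of them. Discard these.

Take a centroid decomposition of $\cT_Q$. It has at most $1+\log_2n$ levels. Each level consists of disjoint subtrees, called pieces, and the next level is obtained by deleting a centroid from each piece. Let $u_i$ be the outer end of $X_i$, and let $U_i$ be the hull of $Y_i\cup\{u_i\}$, which is disjoint from $X_i$. Assign move $i$ to the first centroid that lies in $U_i$. Then $U_i$ is contained in the piece of that centroid. We fix a level and show that at most $42\kappa$ moves are assigned to it.

\emph{Moves from different pieces.}
Every move used below belongs to a piece $\cS$ and has the form $(X\cup C,Y)$, where $C\cup Y\subseteq\cS$ and $X$ is either empty or a component of $\cT_Q-u$ for some $u\in\cS$. Each component of $\cT_Q-\cS$ is then contained in one side of the move. Given another piece $\cS'$, the component of $\cT_Q-\cS$ containing $\cS'$ and the component of $\cT_Q-\cS'$ containing $\cS$ together cover $Q$. Hence moves from different pieces are compatible, and we only need to check compatibility within a piece.

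\emph{Separating $X_i$ from $Y_i$.}
For each centroid $c$, at most one of its moves has $c$ in the hull of $Y_i$. By \eqref{eq:compat}, there are at most $2\kappa$ such moves on the level. Discard them too.

Call the components of $\cT_Q-c$ the \emph{branches} at $c$. Each branch is a tree set with outer end $c$. For a remaining move assigned to $c$, the vertex $c$ lies on the path from the hull of $Y_i$ to $u_i$, possibly with $c=u_i$. Thus $X_i$ is contained in a branch $B_i$, and $Y_i$ is contained in a different branch. Color the branches at each centroid red or blue at random, and keep move $i$ if $B_i$ is red and $Y_i$ lies in a blue branch. Some coloring keeps at least a quarter of the moves. It suffices to show that at most $10\kappa$ moves are kept. We split them into two types.

\emph{Type 1: $h'(Y_i)\le h'(X_i)$.}
For these moves, $\partial h(X_i,Y_i)<-\alpha$. Order the type 1 moves of each centroid arbitrarily. Let $C_i$ be the union of the sets $Y_j$ over the earlier ones with $B_j=B_i$. Within a piece, any two of the moves $(B_i\cup C_i,Y_i)$ are nested or disjoint. By submodularity,
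\[
\partial h(B_i\cup C_i,Y_i)\le\partial h(X_i,Y_i)<-\alpha .
\]
On the other hand, for each red branch $B$ the corresponding terms in $H$ telescope:
\[
\sum_{i:B_i=B}\partial h'(B\cup C_i,Y_i)=h'\Bigl(B\cup\bigcup_{i:B_i=B}Y_i\Bigr)-h'(B)\ge0 .
\]
The inequality holds by \eqref{eq:tree}, because no $Y_i$ contains $c$. Lemma~\ref{lem:bv} now shows that there are at most $2\kappa$ moves of type 1.

\emph{Type 2: $h'(Y_i)>h'(X_i)$.}
For these moves, $\partial h(X_i,Y_i)<h'(Y_i)-h'(X_i)-\alpha$. The sets $X_i$ assigned to a centroid $c$ are subtrees when $\cT_Q$ is rooted at $c$, so they form a laminar family. Order the type 2 moves of $c$ by non-decreasing $|X_i|$, and now put
\[
C_i=\bigcup\{Y_j:\ j\text{ precedes }i\text{ and }X_j\subseteq X_i\}.
\]
Suppose that $j$ precedes $i$. If $X_j\subseteq X_i$, then $C_j\cup Y_j\subseteq C_i$. Otherwise $X_j\cap X_i=\emptyset$, and then $X_j\cup C_j\cup Y_j$ is disjoint from $X_i\cup C_i\cup Y_i$. Hence each of the three families $(\emptyset,Y_i)$, $(C_i,Y_i)$ and $(X_i\cup C_i,Y_i)$ is pairwise compatible. For $f\in\{h,h'\}$, define
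\[
\Phi_i(f)=f(Y_i)-I_f(X_i;Y_i\mid C_i)=\partial f(\emptyset,Y_i)-\partial f(C_i,Y_i)+\partial f(X_i\cup C_i,Y_i).
\]
Three applications of Lemma~\ref{lem:bv} give $\sum_i|\Phi_i(h)-\Phi_i(h')|\le6m$. By Lemma~\ref{lem:mono},
\[
\Phi_i(h)\le\partial h(X_i,Y_i)<h'(Y_i)-h'(X_i)-\alpha .
\]
So all but at most $6\kappa$ of the type 2 moves satisfy $\Phi_i(h')<h'(Y_i)-h'(X_i)$, that is,
\begin{equation}\label{eq:heavy}
I_{h'}(X_i;Y_i\mid C_i)>h'(X_i).
\end{equation}

We claim that \eqref{eq:heavy} forces $X_i=B_i$, and that it holds for at most one move per red branch. Let $B=B_i$. If $X_i\ne B$, then $B\setminus X_i$ contains the inner end of $B$ but not its outer end. Since $Y_i\cup C_i\subseteq Q\setminus B$, \eqref{eq:tree} gives
\[
I_{h'}(X_i;Y_i\mid C_i)\le I_{h'}(X_i;Q\setminus B)=h'(X_i)+h'(B)-h'(B\setminus X_i)\le h'(X_i),
\]
so \eqref{eq:heavy} fails. The moves with $X_i=B$ come last among those with $B_i=B$, and for them $C_i$ is the union of all earlier $Y_j$ with $B_j=B$. Their terms $I_{h'}(B;Y_i\mid C_i)$ are therefore non-negative and telescope to at most $I_{h'}(B;Q\setminus B)=2h'(B)$. At most one of them can exceed $h'(B)$. This proves the claim.

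Within a piece, the moves $(X_i,Y_i)$ that satisfy \eqref{eq:heavy} are thus pairwise disjoint. By \eqref{eq:compat}, there are at most $2\kappa$ of them on the level, and hence at most $8\kappa$ moves of type 2. In total, the level has at most $2\kappa+4(2\kappa+8\kappa)=42\kappa$ moves.
\end{proof}

\paragraph{Predicting min cut values from a sketch.}
Let $R$ be a non-empty closed set. For a tree set $A$ of $R$, define the \emph{offset}
\[
o(A)=h^R_H(A)-h^R_G(A)\in[-m,m],
\]
and let $\tilde o(A)$ be $o(A)$ rounded toward zero to a multiple of $\alpha$. Put $\tilde o(\emptyset)=\tilde o(R)=0$. The \emph{sketch} of $R$ consists of the tree $\cT_R$ and the rounded offsets. From $G$ and the sketch alone, one can compute the prediction
\[
\psi_R(a,b)=\min\bigl\{d_G(S)+\tilde o(S\cap R)\bigr\}.
\]
The minimum is over the sets $S$ that separate $a,b$ and for which $S\cap R$ is $\emptyset$, $R$, or a tree set of $R$.

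Call a pair $\{a,b\}$ \emph{good for $R$} if, for the terminal set $Q=\overline{R\cup\{a,b\}}$, there is no bad move $(X,Y)$ with $Y$ contained in a single component of $\cT-R$.

\begin{lemma}\label{lem:predict}
If $\{a,b\}$ is good for $R$, then $\psi_R(a,b)\le\lambda_H(a,b)+3\alpha$. If in addition $ab$ is an edge of $\cT$, then $\psi_R(a,b)\ge\lambda_H(a,b)-3\alpha$.
\end{lemma}

\begin{proof}
Let $Q=\overline{R\cup\{a,b\}}$, $h=h^Q_G$, $h'=h^Q_H$, $\Delta=h'-h$ and $\lambda=\lambda_H(a,b)$. Call a subset of $Q$ \emph{local} if it is empty or contained in one component of $\cT-R$. Note that $\psi_R(a,b)$ is the minimum of $h(Z)+\tilde o(Z\cap R)$ over the sets $Z\subseteq Q$ that separate $a,b$ and have an allowed trace on $R$.

Let $X$ be a tree set of $Q$, and let $Y\subseteq Q\setminus X$ be local. By goodness (or trivially, if $Y=\emptyset$),
\[
h(X\cup Y)+\Delta(X)\ge\min\bigl\{h'(X\cup Y),\ \max\{h'(X),h'(Y)\}\bigr\}-\alpha .
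\]
If $X\cup Y$ separates two terminals, then so does $X$ or $Y$. Therefore
\begin{equation}\label{eq:oneflip}
h(X\cup Y)+\Delta(X)\ge\lambda_H(s,t)-\alpha\qquad\text{whenever $X\cup Y$ separates $s,t\in Q$.}
\end{equation}

Next, let $X$ be a tree set of $Q$ such that $A=X\cap R$ is a tree set of $R$, with ends $u,v$. Put $\mu=\lambda_H(u,v)$, which equals $h^R_H(A)$ by \eqref{eq:tree}. Suppose that $Z\subseteq Q$ has $Z\cap R=A$, that $Z\setminus X$ and $X\setminus Z$ are local, and that exactly one of $X,Z$ separates $a,b$. We claim that
\begin{equation}\label{eq:twoflip}
h(Z)+\Delta(X)\ge\lambda+\mu-h'(X)-2\alpha .
\end{equation}
Indeed, both $Z\cup X$ and $Z\cap X$ separate $u,v$, and one of them separates $a,b$. Apply \eqref{eq:oneflip} to $(X,Z\setminus X)$ and to $(Q\setminus X,X\setminus Z)$, and use the symmetry of $h$ and $\Delta$. This gives
\[
h(Z\cup X)+h(Z\cap X)+2\Delta(X)\ge\lambda+\mu-2\alpha .
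\]
By submodularity, the left side is at most $h(Z)+\Delta(X)+h'(X)$, which proves \eqref{eq:twoflip}.

\emph{The upper bound.}
Let $e$ be a lightest edge on the path from $a$ to $b$ in $\cT$, and let $X$ be the trace on $Q$ of the side of $e$ that contains $a$. Then $X$ is a tree set of $Q$ and $h'(X)=\lambda$. If one side of $e$ contains no vertex of $R$, then $X$ or $Q\setminus X$ is local and disjoint from $R$. In this case goodness gives $\psi_R(a,b)\le h(X)\le\lambda+\alpha$.

Otherwise $e$ lies in the hull of $R$, and $A=X\cap R$ is a tree set of $R$ with $\mu=h^R_H(A)\le\lambda$. Let $a'$ and $b'$ be the vertices of the hull of $R$ nearest to $a$ and $b$. The paths from $a$ to $a'$ and from $b$ to $b'$ lie on opposite sides of $e$, so $Q=R\cup\{a,a',b,b'\}$. These paths meet $R$ at most in $a'$ and $b'$. Hence both $X\setminus R$ and $(Q\setminus X)\setminus R$ are local.

Choose $Z\subseteq Q$ with $Z\cap R=A$ and $h(Z)=h^R_G(A)$, so that $o(A)=\mu-h(Z)$. If $Z$ separates $a,b$, then $\psi_R(a,b)\le h(Z)+o(A)+\alpha\le\lambda+\alpha$. If it does not, then \eqref{eq:twoflip} gives $h(Z)+\Delta(X)\ge\mu-2\alpha$, and so
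\[
\psi_R(a,b)\le h(X)+\mu-h(Z)+\alpha\le h(X)+\Delta(X)+3\alpha=\lambda+3\alpha .
\]

\emph{The lower bound.}
Suppose that $ab$ is an edge of $\cT$. If it lies in the hull of $R$, then $Q=R\cup\{a,b\}$. If not, then $Q\setminus R$ lies on the path from the farther of $a,b$ to that hull. In both cases $Q\setminus R$ is local. Let $Z\subseteq Q$ separate $a,b$, and put $A=Z\cap R$. If $A$ is $\emptyset$ or $R$, then $Z$ or $Q\setminus Z$ is local and disjoint from $R$, so $h(Z)\ge h'(Z)-\alpha\ge\lambda-\alpha$.

Now let $A$ be a tree set of $R$ with ends $u,v$, and let $\mu=\lambda_H(u,v)$. It suffices to show that $h(Z)+o(A)\ge\lambda-2\alpha$. Since $h(Z)+o(A)\ge h^R_G(A)+o(A)=\mu$, we may assume $\mu<\lambda$. A lightest edge on the path from $u$ to $v$ in $\cT$ defines a tree set $X$ of $Q$ with $X\cap R=A$ and $h'(X)=\mu$. As $\mu<\lambda$, the set $X$ does not separate $a,b$. Moreover, $o(A)\ge\mu-h(X)=\Delta(X)$. By \eqref{eq:twoflip},
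\[
h(Z)+o(A)\ge h(Z)+\Delta(X)\ge\lambda-2\alpha.\qedhere
\]
\end{proof}

To find sets $R$ for which most pairs are good, we use a leave-one-out argument in the style of~\cite{HLW94}. We then pass from most pairs to all pairs by the minimax theorem and a majority vote, as in the sample compression scheme of~\cite{MY16}.

\begin{lemma}\label{lem:loo}
Let $p_0,\dots,p_K$ be pairs of vertices, where $K\ge1$, and let $R_i$ be the closure of $\bigcup_{j\ne i}p_j$. Then $p_i$ is good for $R_i$ for all but at most $400\kappa(1+\log_2n)$ indices $i$.
\end{lemma}

\begin{proof}
Let $Q$ be the closure of $\bigcup_jp_j$. Then $Q=\overline{R_i\cup p_i}$ for every $i$. Adding one vertex to a closed set enlarges the closure by at most two vertices, so $|Q\setminus R_i|\le4$. Each vertex of $Q$ is the median of three endpoints of the pairs, so it lies in $Q\setminus R_i$ for at most three indices $i$. Thus each set $Q\setminus R_i$ meets at most eight of the others.

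Among the indices for which $p_i$ is not good, we can therefore select at least a ninth whose sets $Q\setminus R_i$ are pairwise disjoint. Each selected index has a bad move $(X_i,Y_i)$ with $Y_i$ in one component of $\cT-R_i$. The hull of $Y_i$ in $\cT_Q$ is then contained in $Q\setminus R_i$. These hulls are pairwise disjoint, and Lemma~\ref{lem:bad} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Fix $G$ and $m$. We cover $\{\lambda_H:\|G-H\|_1\le m\}$ by $\exp(O(\kappa\log^3n))$ balls of radius $3\alpha$, and the theorem follows by rescaling $\alpha$. If $\kappa\le1$, one ball suffices. If $\kappa>n^2$, a grid gives a cover of size $(\kappa+1)^{n^2}\le(n^2+1)^\kappa$. So assume $1<\kappa\le n^2$, fix $H$, and let $K=\lceil1600\kappa(1+\log_2n)\rceil$.

Draw $p_0,\dots,p_K$ independently from any distribution on pairs. By symmetry and Lemma~\ref{lem:loo}, $p_0$ is good for $R_0$ with probability at least $3/4$, and $|R_0|\le4K$. By the minimax theorem, there is a distribution on non-empty closed sets of size at most $4K$ under which every fixed pair is good with probability at least $3/4$. By Hoeffding's inequality and a union bound, there are such sets $R^1,\dots,R^r$, with $r=O(\log n)$ odd, such that every pair is good for more than half of them.

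Let $\psi(a,b)$ be the median of the numbers $\psi_{R^j}(a,b)$. By Lemma~\ref{lem:predict}, $\psi\le\lambda_H+3\alpha$ on all pairs, and $\psi\ge\lambda_H-3\alpha$ on the edges of $\cT$. Define
\[
\hat\lambda(a,b)=\max_{a=v_0,v_1,\dots,v_q=b}\ \min_{1\le j\le q}\psi(v_{j-1},v_j),
\]
where the maximum is over all sequences of distinct vertices from $a$ to $b$. For each such sequence, $\lambda_H(a,b)\ge\min_j\lambda_H(v_{j-1},v_j)$, so $\hat\lambda(a,b)\le\lambda_H(a,b)+3\alpha$. The path from $a$ to $b$ in $\cT$ shows that $\hat\lambda(a,b)\ge\lambda_H(a,b)-3\alpha$.

The vector $\hat\lambda$ is determined by $G$ and the $r$ sketches. A sketch is a tree on at most $4K$ vertices of $V$, with one of at most $2\kappa+1$ offsets on each edge. There are therefore $n^{O(K)}$ possible sketches. As $H$ varies, $\hat\lambda$ takes at most $n^{O(Kr)}=\exp(O(\kappa\log^3n))$ values.
\end{proof}

\section{Lower Bounds}

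We record how close our two privacy theorems are to optimal. The lower bound for min cut values is a direct combination of two known results.

The first is the reduction in~\cite[Section~4]{APMC}. It maps each $x\in\{0,1\}^d$ to a graph $G_x$ on $d+2$ vertices, with a source $s$ and vertices $v_0,\dots,v_d$, such that
\[
\lambda_{G_x}(s,v_{k-1})=d+1+\sum_{j\le k}x_j\qquad\text{for all }k\in[d].
\]
Strings that differ in one bit are mapped to edge-neighboring graphs.

The second is due to Harrison and Leeman~\cite[Theorem~1]{HL26}, and for $\delta=0$ also to Bairaktari, Dahl and Larsen~\cite{BDL26}. Let $\eps\le1$ and $\delta\le1/d$, and let $d\eps$ exceed a sufficiently large constant. Then every $(\eps,\delta)$-DP algorithm for the prefix sums of $x\in\{0,1\}^d$ has expected $\ell_\infty$ error $\Omega(\log^2(d\eps)/\eps)$ on some input. Taking $d=n-2$ gives the following.

\begin{corollary}\label{cor:lower}
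Let $\eps\le1$ and $0\le\delta\le1/n$, and let $n\eps$ exceed a sufficiently large constant. In the edge-neighboring model, every $(\eps,\delta)$-DP algorithm that releases all min cut values from a fixed source has expected maximum error $\Omega(\log^2(n\eps)/\eps)$ on some $n$-vertex graph.
\end{corollary}

Finally, the packing argument~\cite{HT10} gives a converse to Theorem~\ref{thm:generic}. Coverability thus characterizes the accuracy of pure DP for Lipschitz queries, up to polylogarithmic factors in the error and in $\eps$.

\begin{proposition}
Let $F$ be $1$-Lipschitz. Suppose that some $\eps$-DP algorithm, in the sense of Definition~\ref{def:dp}, estimates $F(x)$ to within $\alpha/2$ in $\ell_\infty$ with probability at least $1/2$ on every input $x$. Then $F$ is $(\alpha,\eps+1/\alpha)$-coverable.
\end{proposition}

\begin{proof}
For $m\le\alpha$, one ball suffices. For $m>\alpha$, take a maximal subset of $\{F(x'):\dist(x,x')\le m\}$ whose points are pairwise more than $\alpha$ apart. It is a cover of radius $\alpha$. The balls of radius $\alpha/2$ around its points are disjoint, and on input $x$ the output lands in each of them with probability at least $e^{-\eps m}/2$. So there are at most $2e^{\eps m}\le e^{(\eps+1/\alpha)m}$ points.
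\end{proof}

\section*{Declaration of AI Use}
The new results in this paper were derived and written up by an AI system. The proofs have not been refereed or formally verified.

\appendix

\section{Proof of the Monogamy Inequality}\label{app:mono}

The argument below is the proof by contraction from~\cite{BNOSSW15}.

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
After expanding the definitions, the lemma states that
\[
h(X\cup Y)+h(X\cup C)+h(Y\cup C)\ge h(X)+h(Y)+h(C)+h(X\cup Y\cup C).
\]
Let $S_1,S_2,S_3\subseteq V$ attain the three terms on the left. Label each vertex by the string in $\{0,1\}^3$ that records which of these sets contain it, and let $V_\sigma$ be the set of vertices with label $\sigma$. The sets $V_{110}$, $V_{101}$, $V_{011}$ and $V\setminus V_{000}$ have traces $X$, $Y$, $C$ and $X\cup Y\cup C$. So the right side is at most $\sum_\sigma d_G(V_\sigma)$, where $\sigma$ ranges over the four strings of even weight.

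Consider an edge whose endpoints have different labels, since other edges contribute to neither side. On the left, it is counted as many times as the Hamming distance between the labels. In the sum, it is counted once for each endpoint whose label has even weight. Distinct strings of even weight are at distance two, so the first count is at least the second.
\end{proof}

\end{document}
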